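\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}
\def\J{\mathcal J}\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Random walk at zero speed in a diffusive field:\\ critical exponents and failure of the Einstein relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a nearest-neighbor random walk on $\Z$ whose local drift takes both signs and increases with the sum of a dynamic random field and a bias $u$. The field is the slope of an Edwards--Wilkinson interface. It is conservative and reversible, relaxes diffusively, and has spatial correlations of order $|x|^{-2\delta}$. For small $\delta$ we determine the critical exponents of the walk, with no symmetry or weak-coupling assumption on its rates. There is a critical bias $u_c$ near which the speed is of exact order $|u-u_c|^{1/\delta}$. At $u_c$ the displacement is of exact order $\sqrt t$, and no scaling limit is Gaussian. In particular, the Einstein relation fails. For the exclusion process, which corresponds to $\delta=1/2$ and is not covered here, these are the exponents predicted by Huveneers.
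\end{abstract}

\section{Introduction: model, results and motivation}

\subsection{Model}

Fix $\delta\in(0,1/4]$ and let $p_t$ be the heat kernel of $\partial_x^2$. The environment is the continuous, centered, stationary Gaussian field $\phi$ on $\R\times\R$ with
\begin{equation}\label{cov}
\E[\phi(0,0)\phi(x,t)]=(p_{|t|}*Q)(x),\qquad Q(x)=\delta^{-1}(1+|x|)^{-2\delta}.
\end{equation}
It is a reversible Markov process in $t$ and solves the conservation law
\[
\partial_t\phi=\partial_x^2\phi+\sqrt2\,\partial_x\zeta,
\]
where $\zeta$ is white in time and has spatial covariance $Q$. Thus $\phi$ is the slope of an Edwards--Wilkinson interface with correlated noise. It is also the equilibrium fluctuation field of the Simple Symmetric Exclusion Process (SSEP), convolved with a fixed long-range kernel. Its average over an interval of length $\ell$ has order $\ell^{-\delta}$, against $\ell^{-1/2}$ for the centered SSEP.

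Let $\alpha,\beta\colon\R\to[0,\infty)$ be bounded, with $\alpha$ non-decreasing, $\beta$ non-increasing and
\begin{equation}\label{nest}
\alpha(-\infty)<\beta(-\infty),\qquad \alpha(+\infty)>\beta(+\infty).
\end{equation}
Given $\phi$ and a \emph{bias} $u\in\R$, the random walk $X$ starts at $0$ and jumps
\begin{equation}
\begin{aligned}
&x\to x+1\quad\text{at rate}\quad\alpha(\phi(x,t)+u),\\
&x\to x-1\quad\text{at rate}\quad\beta(\phi(x,t)+u).
\end{aligned}
\end{equation}
Its annealed law is denoted by $\P_u$. Two examples are of particular interest. If the rates depend only on $\xi_t(x)=\mathbf 1\{\phi(x,t)+u>0\}$, we get the two-state rule of \cite{AdSV}, now with opposite drifts on occupied and vacant sites, and $u$ is a smooth parametrization of the density. If
\begin{equation}\label{heatbath}
\alpha(y)=\beta(-y)=(1+e^{-2y})^{-1},
\end{equation}
then $X$ is the heat-bath motion of a particle on the interface, and $u$ is an external force.

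\subsection{Results}

For all $\alpha,\beta$ as above there is $\delta_0=\delta_0(\alpha,\beta)>0$ such that the following four theorems hold for every $\delta\in(0,\delta_0]$. The constants $c,C\in(0,\infty)$ in them depend only on $\alpha,\beta,\delta$.

\begin{theorem}[Critical exponent of the speed]\label{T1}
There is a non-decreasing $v\colon\R\to\R$ such that, for every $u$,
\begin{equation}\label{LLN}
v(u-)\le\liminf_{t\to\infty}\frac{X_t}t\le\limsup_{t\to\infty}\frac{X_t}t\le v(u+)\qquad\P_u\text{-a.s.}
\end{equation}
Moreover, there is $u_c\in\R$ such that
\begin{equation}\label{speed}
c\,s^{1/\delta}\le\pm v(u_c\pm s)\le C\,s^{1/\delta}\qquad\text{for all }s\in(0,1].
\end{equation}
\end{theorem}

In particular, the law of large numbers holds for all but countably many $u$, and it holds at $u_c$ with speed zero.

\begin{theorem}[Fluctuations at zero speed]\label{T2}
For all $r\ge1$,
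\begin{align}
\P_{u_c}\Big(\sup_{s\le t}|X_s|\ge r\sqrt t\Big)&\le Ce^{-cr^{\delta}}&&\text{if }t\ge1,\label{upper}\\
\P_{u_c}\big(\pm X_t\ge r\sqrt t\big)&\ge ce^{-Cr^{5\delta}}&&\text{if }t\ge Cr^2.\label{lower}
\end{align}
Consequently $ct\le\Var_{u_c}(X_t)\le Ct$ for large $t$.
\end{theorem}

\begin{theorem}[No central limit theorem]\label{T3}
Under $\P_{u_c}$ the processes $(X_{nt}/\sqrt n)_{t\ge0}$ are tight in the Skorohod space. Every limit point is continuous, and its value at time $1$ is not Gaussian.
\end{theorem}

Without the field, the walk \eqref{heatbath} has speed $\tanh u$, and at $u=0$ it has variance $t$. Its mobility $v'(0)$ equals its diffusion coefficient, which is the Einstein relation. In the field, the walk still spreads diffusively but no longer responds linearly.

\begin{theorem}[Failure of the Einstein relation]\label{T4}
For the rates \eqref{heatbath} we have $u_c=0$ and
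\[
\lim_{u\to0}\frac{v(u)}u=0<\liminf_{t\to\infty}\frac{\Var_0(X_t)}t .
\]
\end{theorem}

Sections \ref{earlier} and \ref{zero} describe earlier work and the scope of these results. Section~\ref{construction} constructs the walk and splits the field into scales. The main argument is the renormalization in Section~\ref{renorm}, from which the theorems are deduced in Section~\ref{limits}.

\subsection{Random walks in slowly mixing environments}\label{earlier}

In a static environment on $\Z$, traps can produce transience with zero speed and anomalous fluctuations \cite{So,KKS,Si}. For dynamic environments, general laws of large numbers are available under sufficiently fast mixing \cite{AdHR,BHT}. Conservative environments do not satisfy these mixing conditions.

For the SSEP, Avena, dos Santos and V\"ollering \cite{AdSV} proved a law of large numbers, a central limit theorem and an Einstein relation when both local drifts are large and point the same way. They singled out opposite drifts as the setting in which anomalies might appear. In that setting, limit theorems were proved for fast and slow exclusion in \cite{HS15}. Hil\'ario, Kious and Teixeira \cite{HKT} obtained a law of large numbers for all but at most two densities, and Gaussian fluctuations when the speed is non-zero. Conchon-Kerjan, Kious and Rodriguez \cite{CKR} then showed that the speed is strictly monotone, so that it vanishes at no more than one density.

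\subsection{The zero-speed problem}\label{zero}

At zero speed the walk cannot leave its past behind, and regeneration breaks down. The size of the fluctuations, the regularity of the speed near this point, and their link through an Einstein relation are listed as open in \cite[Section 1.2]{CKR}. Simulations have led to conflicting predictions \cite{AT,Go,Hu}. Huveneers \cite{Hu} argued that a particle in a diffusive environment ends up trapped and carried by it. He predicted fluctuations of order $\sqrt t$ and a speed quadratic in the force, both up to possible logarithms.

The closest rigorous results are \cite{BHKT} and \cite{HS20}. The first gives a lower bound $t^{\eps}$ on the fluctuations of weakly coupled symmetric walks in positively associated, polynomially mixing fields. The second proves trapping and diffusive scaling in a Brownian potential that evolves by the heat equation \emph{without noise}. There the small scales are smoothed out as time goes on. In a stationary environment they persist, and they are much stronger than the large scales that are supposed to trap the walk.

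Our theorems confirm the trapping picture in a stationary conservative environment. A bias $s$ dominates the field beyond the length $\ell=s^{-1/\delta}$. The walk crosses this length in the time $\ell^2$ that the field needs to rearrange, which gives the speed $s^{1/\delta}$. The exponent of $\ell$ is the one that Weinrib \cite{We} predicted for long-range correlated percolation. Setting $\delta=1/2$ gives the quadratic law of \cite{Hu}.

We do \emph{not} settle the case $\delta=1/2$, and we prove nothing about the SSEP itself. The proof needs consecutive scales of the field to have nearly equal amplitudes, and the resulting $\delta_0$ is very small. We also do not show that the limit in Theorem \ref{T3} is unique.

Several tools come from earlier work. Finite-range decompositions of Gaussian fields are classical \cite{BT,Ba}, and Lemma \ref{FRD} is a parabolic variant. Trading the tail of such a decomposition for a small change of level is a device from level-set percolation \cite{DGRS}. Lemma \ref{sprinkle} follows the sprinkling schemes of \cite{HKT,CKR}. The main new ingredient is the induction of Section \ref{renorm}.

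\section{Construction of the model}\label{construction}

In Sections \ref{construction} and \ref{renorm}, the constants $c,C$ are absolute. In particular they do not depend on $\delta$ or on the scale.

\subsection{Graphical representation and subwalks}

Attach to each $x\in\Z$ two unit-intensity Poisson processes on $\R\times[0,\infty)$, all independent of each other and of the field. We call them the clocks. Let $f\colon\R^2\to\R$ be measurable. A point $(t,y)$ of the first process is an \emph{$f$-arrow} with value $+1$ at $(x,t)$ if $y<\alpha(f(x,t))$. A point of the second is an $f$-arrow with value $-1$ if $y<\beta(f(x,t))$. An \emph{$f$-walk} follows the $f$-arrows, so $X$ is the $(\phi+u)$-walk from $(0,0)$.

An \emph{$f$-subwalk} is a right-continuous, piecewise constant path $\gamma$ in $\Z$ such that, at all times,
\[
\gamma(t)\le\gamma(t-)+a,
\]
where $a$ is the value of the $f$-arrow at $(\gamma(t-),t)$, or $0$ if there is none. It is a walk that may also step down whenever it likes, and it plays the role of the minimal walker of \cite{AdSV}. We use three properties throughout.
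\begin{enumerate}
\item An $f$-subwalk is a $g$-subwalk if $g\ge f$ on the closure of its graph.
\item Subwalks can be concatenated by stepping down from one to the next.
\item An $f$-walk that is weakly to the right of an $f$-subwalk remains so.
\end{enumerate}
The last property holds because arrows have length one and never occur simultaneously.

We write ``$(x,s)\to(y,t)$ in $I$ for $f$'' if there is an $f$-subwalk on $[s,t]$ with values in the interval $I\ni x$ such that $\gamma(s)\le x$ and $\gamma(t)\ge y$. To decide this it suffices to test the walk from $(x,s)$ whose jumps beyond $\max I$ are suppressed. The event is increasing in $f$ and depends only on $f$ and the clocks in $I\times[s,t]$.

Changing the signs of space and of the field turns $(\alpha,\beta)$ into $(\beta(-\,\cdot),\alpha(-\,\cdot))$ and preserves our assumptions. Every statement below therefore has a \emph{mirror image}, in which subwalks become superwalks.

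\subsection{Decomposition of the field into scales}

Put $a_j=2^{-j\delta}$.

\begin{lemma}\label{FRD}
We can realize $\phi=\sum_{j\ge0}\phi_j$, where the $\phi_j$ are independent, continuous, centered, stationary Gaussian fields whose laws are invariant under $x\mapsto-x$. The covariance of $\phi_j$ vanishes if $|x|\ge2^j$ or $|t|\ge4^j$, and
\begin{equation}\label{incr}
\Var\phi_j(0,0)\le Ca_j^2,\qquad \E\big[(\phi_j(x,t)-\phi_j(0,0))^2\big]\le Ca_j^2\,2^{-j}(|x|+|t|^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
The spectral density of $\phi$ is $S(q,\omega)=2q^2\widehat Q(q)/(q^4+\omega^2)$. We split $\widehat Q$ and the denominator separately.

We have $Q(x)=\int_0^\infty(r-|x|)_+Q''(r)\,dr$ with $0\le Q''(r)\le3(1+r)^{-2-2\delta}$. Let $Q_j$ be the integral over $r\le2^{j-1}$, and let $Q_{-1}=0$. The Fourier transform of $(r-|x|)_+$ lies between $0$ and $\min(r^2,4/q^2)$. Hence $\widehat Q_j\uparrow\widehat Q$ and
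\begin{equation}\label{Qj}
\widehat Q_j\le Ca_j^22^j,\qquad 0\le\widehat Q_j-\widehat Q_{j-1}\le\frac{Ca_j^22^j}{1+4^jq^2}.
\end{equation}

Next let $g(x,t)=\chi(x,t)p_t(x)\mathbf 1_{t>0}$, where $\chi\in C_c^\infty$ is even in $x$ and equals $1$ near the origin. Then $(\partial_t-\partial_x^2)g$ is a Dirac mass plus a $C_c^\infty$ function. So $y=(q^4+\omega^2)|\widehat g|^2$ is bounded by some $Y>2$, and $1-y$ is the transform of a $C_c^\infty$ function. For a large integer $N$, the function
\[
w=(1-y)^2(1-y/Y)^N
\]
takes values in $[0,1]$ and is the transform of a $C_c^\infty$ function. Since $1-w$ is $y$ times a polynomial in $y$, the quotient $(1-w)/(q^4+\omega^2)$ is the transform of a compactly supported integrable function. After a parabolic rescaling of $w$, both supports lie in $[-\frac14,\frac14]^2$.

Set $w_i(q,\omega)=w(2^iq,4^i\omega)$, $W_j=w_0\cdots w_j$, $W_{-1}=1$ and
\[
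S_j=\frac{2q^2}{q^4+\omega^2}\,\widehat Q_j\,(1-W_j).
\]
Then $S_j$ is even in each variable and increases a.e.\ to $S$. Because $1-W_j=\sum_{i\le j}(1-w_i)W_{i-1}$, the inverse transform of $S_j$ is supported in $\{|x|\le2^j,|t|\le4^j\}$. It is also continuous, so it vanishes on the boundary of this set. Let $\phi_j$ have spectral density $S_j-S_{j-1}$. By \eqref{Qj}, and since $W_{j-1}\le C/(1+4^jq^2)$ for $j\ge1$,
\[
S_j-S_{j-1}\le\frac{2q^2}{q^4+\omega^2}\cdot\frac{Ca_j^22^j}{1+4^jq^2}.
\]
The inverse transform in $\omega$ of the first factor is $e^{-q^2|t|}$. Integrating in $q$ gives \eqref{incr}, and hence continuous versions. The series converges locally uniformly by \eqref{dudley} below.
\end{proof}

\subsection{Extremes of the field}

Write $\phi_{\le j}=\sum_{i\le j}\phi_i$ and $\phi_{j,k}=\sum_{j<i\le k}\phi_i$, where $k=\infty$ is allowed. Let
\[
B_j(x,t)=[x-4\cdot2^j,x+4\cdot2^j]\times[t,t+4^j],\qquad B_j=B_j(0,0).
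\]

\begin{lemma}\label{field}
There are absolute constants $c_1,C_1,m_0$ such that, for $\delta\le1/m_0$, $j\ge0$ and $r\ge0$:
\begin{enumerate}
\item[(a)] $\P(\sup_{B_j}|\phi_{j,k}|>ra_j)\le Ce^{-c\delta^2r^2}$ for $j\le k\le\infty$;
\item[(b)] $\P(\sup_{B_{j+m}}|\phi_{j,j+m}|>m^2a_j)\le Cm^{-1/2}$ for $m\ge1$;
\item[(c)] $\P(\min_{B_j}\phi_{j,j+m}\ge(c_1\sqrt m-C_1)a_j)\ge1/4$ for $1\le m\le1/\delta$;
\item[(d)] $\P(\min_{B_j}\phi_{j,k}\ge ra_j)\ge ce^{-Cr^2}$ for $j+m_0\le k\le\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{incr}, Dudley's entropy bound and Gaussian concentration,
\begin{equation}\label{dudley}
\P\Big(\sup_{B_i}|\phi_i|>ra_i\Big)\le Ce^{-cr^2},\qquad \E\big[\osc_{B_j}\phi_i\big]\le Ca_i2^{-(i-j)/2}\quad(i\ge j).
\end{equation}
Summing sub-Gaussian norms gives (a), because $\sum_{i>j}a_i\le Ca_j/\delta$. Covering $B_{j+m}$ by $C8^m$ translates of $B_i$ gives $\E\sup_{B_{j+m}}|\phi_i|\le C\sqrt m\,a_j$ for $j<i\le j+m$. Then (b) follows from Markov's inequality.

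Evaluating \eqref{cov} at $(2^j,0)$ and using Lemma \ref{FRD}, we find that the variance of $\phi_{j,\infty}$ is $Q(2^j)+O(a_j^2)$. Therefore
\[
\Var\phi_{j,j+m}(0,0)\ge Q(2^j)-Q(2^{j+m})-Ca_j^2\ge(cm-C)a_j^2\qquad(m\le1/\delta).
\]
Also $\E\osc_{B_j}\phi_{j,k}\le Ca_j$ for all $k$, by \eqref{dudley}. These two facts give (c).

For (d), let $\psi=\phi_{j,k}$, $Y=\psi(0,0)$ and $\sigma^2=\Var Y$. If $m_0$ is large, then $\sigma\ge a_j$ and the correlation $\varrho(z)=1-\E[(\psi(z)-Y)^2]/(2\sigma^2)$ is at least $1/2$ on $B_j$. The field $\psi-\varrho Y=(\psi-Y)+(1-\varrho)Y$ is independent of $Y$, and the supremum of its modulus on $B_j$ has mean at most $Ca_j$. So the probability in (d) is at least $\frac12\P(Y\ge2(r+C)a_j)$.
\end{proof}

\section{Renormalization}\label{renorm}

Let $G_j(f;x,t)$ be the event that
\[
(x,t)\to(x+2^j,t+4^j)\ \text{ in }\ [x-2^j,x+2^{j+1}]\ \text{ for }f,
\]
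and put $G_j(f)=G_j(f;0,0)$. With $\eps_0=2^{-40}$, call a bias $u$ \emph{right-good at scale $j$} if
\[
\P\big(G_j(\phi_{\le j}+u)\big)\ge1-\eps_0 .
\]
Every larger bias is then right-good too. \emph{Left-good} is the mirror notion. The goal of this section is the following statement.

\begin{theorem}\label{main}
If $\delta\le\delta_0(\alpha,\beta)$, then there are $u_c\in\R$, $\Lambda_0<\infty$ and an infinite set $\J$ of positive integers with bounded gaps such that, at every scale $j\in\J$, the bias $u_c+\Lambda_0a_j$ is right-good and $u_c-\Lambda_0a_j$ is left-good.
\end{theorem}

Here is the idea. Suppose that a window of width $2Aa_j$ separates left-good from right-good biases at scale $j$. Since $a_j$ decreases slowly, it is enough to shrink the window by $2a_j$ within a bounded number of scales. The new scales create many \emph{thick} places, where the field is high enough to make up for the smaller bias. We have to show that the walk profits from them. Away from these places we compare with the walk at the center of the window, about which we know nothing, and we distinguish cases. If that walk is very mobile, it sweeps across the whole box in every unit of time, and two thick places per unit of time are enough. If it is not, it is at most diffusive, and we show that it cannot avoid the thick places while they steer it slowly.

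\medskip\noindent\textbf{Conventions.} Fix $j$, $u_j$ and $A$, and assume that
\begin{equation}\label{hyp}
u_j+Aa_j\text{ is right-good and }u_j-Aa_j\text{ is left-good at scale }j.
\end{equation}
We work in \emph{$j$-units}: space is measured in units of $2^j$, time in units of $4^j$, and fields and changes of bias in units of $a_j$. Put $f_0=\phi_{\le j}+u_j$. This field has range $1$ in space and in time. \emph{Level $s$} means the bias $u_j+sa_j$. We write $M=2^m$ and consider only $m$ such that
\begin{equation}\label{standing}
m\le1/\delta,\qquad A\ge2m^2+2 .
\end{equation}
``Large $m$'' means larger than an absolute constant. By Lemma \ref{field}(b), with probability tending to $1$ as $m\to\infty$,
\begin{equation}\label{flat}
|\phi_{j,j+m}|\le m^2\quad\text{on }B_{j+m}=[-4M,4M]\times[0,M^2].
\end{equation}

\begin{lemma}\label{chain}
Let $f$ be a stationary field independent of the clocks, and let $D\le M/4$ and $T\le DM/2$ be positive integers. If $(0,0)\to(D,T)$ in $[-M/4,M/4]$ for $f$ with probability at least $1-\eps$, then $\P(G_{j+m}(f))\ge1-M^2\eps$.
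\end{lemma}

\begin{proof}
Use the translates of the event to $(\min(lD,3M/2),lT)$ for $0\le l<M^2/T$. The last of these points has position $3M/2$. The concatenated subwalk stays in $[-M/4,7M/4]$ and is at least $5M/4$ at time $M^2$.
\end{proof}

\begin{lemma}\label{peierls}
Let $u$ be right-good at scale $j$ and let $K\ge1$ be an integer. With probability at least $1-4^{-K}$,
\[
(0,0)\to(K,2K-1)\ \text{ in }\ [-K,2K]\ \text{ for }\phi_{\le j}+u .
\]
Consequently, for large $m$, level $A+m^2$ is right-good at scale $j+m$.
\end{lemma}

\begin{proof}
Call $(x,i)\in\Z^2$ open if $G_j(\phi_{\le j}+u;x,i)$ occurs, and closed otherwise. Start at $(0,0)$. Move from an open $(x,i)$ to $(x+1,i+1)$, and from a closed one to $(x-1,i)$. No point is visited twice, and the states of points in one residue class modulo $(4,2)$ are independent. By a union bound over the possible sequences of states, the probability that at least $K$ of the first $3K$ points are closed is at most $2^{3K}\eps_0^{K/8}=4^{-K}$. Otherwise the subwalks of the first $2K-1$ open points concatenate to the required one. For the last assertion, take $K=M/16$ and use Lemma \ref{chain} and \eqref{flat}.
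\end{proof}

Let $\pi^+(w)$ be the probability that, during a subinterval of $[0,1]$, some $f_0$-walk goes from $0$ to $w$ inside $[0,w]$. Define $\pi^-(w)$ likewise for crossings from $w$ to $0$. We say that $f_0$ \emph{sweeps right at width $M$} if $\pi^+(3M)\ge1-M^{-3}$, and that it \emph{sweeps left} if the same holds for $\pi^-$.

A crossing of a strip contains a crossing of each substrip, and strips at distance $1$ are independent. Hence, if $f_0$ does not sweep in direction $\pm$ at width $M$, then
\begin{equation}\label{exptail}
\pi^\pm(w)\le(1-M^{-3})^{\lfloor w/(3M+1)\rfloor}\qquad\text{for all }w.
\end{equation}

\begin{lemma}\label{sweep}
\textup{(i)} For large $m$, if $f_0$ sweeps right at width $M$, then level $A-1$ is right-good at scale $j+m$. Fix such an $m=m_1$ and put $M_1=2^{m_1}$.

\textup{(ii)} For large $m$, if $f_0$ sweeps right at width $M$ and does not sweep left at width $M_1$, then level $m^2$ is right-good at scale $j+m$.
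\end{lemma}

\begin{proof}
With probability at least $1-1/M$, each time interval $[i,i+1]$ with $0\le i<M^2$ contains a rightward crossing of $[-M,2M]$ by an $f_0$-walk. Let $f\ge f_0$ on $B_{j+m}$. Suppose that on each $[i,i+1]$ there are two $f$-subwalks in $[-M,2M]$, the first starting at or below $0$ and the second ending at or above $M$. Follow the first until the crossing starts, step down to $-M$, follow the crossing to $2M$, and step down to the second. This shows that $(0,i)\to(M,i+1)$ in $[-M,2M]$ for every $i$, so $G_{j+m}(f)$ occurs. It remains to find the two subwalks.

(i) Take $f=f_0+\phi_{j,j+m}+A-1$, which is at least $f_0$ on $B_{j+m}$ under \eqref{flat}. Put $h=\lceil m^{1/5}\rceil$. Call $(x,i)$ thick if $G_j(f_0+A;x,i)$ occurs and $\phi_{j,j+m-h}\ge h^2+1$ on $B_j(x,i)$. For large $m$ this has probability at least $1/8$, by \eqref{hyp} and Lemma \ref{field}(c). For fixed $i$, these events are independent as $x$ ranges over $2^{m-h+1}\Z$. So, outside an event of probability $2M^2(7/8)^{2^{h-2}}\to0$, for every $i$ there are thick points with $x\in[-M/2,0]$ and with $x\in[M,3M/2]$. By Lemma \ref{field}(b), $|\phi_{j+m-h,j+m}|\le h^2$ on $B_{j+m}$ with probability tending to $1$. In that case $f\ge f_0+A$ on the boxes of these thick points, and they supply the two subwalks.

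(ii) Take $f=f_0+\phi_{j,j+m}+m^2$. For $x\in\{0,2M\}$, run the $f_0$-walk from $(x,i)$ with its jumps beyond $x$ suppressed. This subwalk stays in $[x-M/2,x]$ until time $i+1$, unless that strip is crossed leftwards. Finally, $2M^2\pi^-(M/2)\to0$ by \eqref{exptail} at width $M_1$.
\end{proof}

Fix $m_2>m_1$ large enough for Lemmas \ref{peierls} and \ref{sweep}(ii), and put $M_2=2^{m_2}$. In the next two lemmas we assume that
\begin{equation}\label{nosweep}
f_0\text{ sweeps in neither direction at width }M_2 .
\end{equation}
By \eqref{exptail} and a union bound over strips, for all integers $D,b\ge1$ the following holds with probability at least $1-CD^2e^{-cb}$:
\begin{equation}\label{calm}
\begin{gathered}
\text{every $f_0$-walk started in $[-D,D]$ at an integer time in $[0,D]$}\\
\text{stays within $b$ of its starting point for one unit of time.}
\end{gathered}
\end{equation}
In particular, the $f_0$-walk $Z$ from $(0,0)$ satisfies, for integers $T\ge1$,
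\begin{equation}\label{crude}
\P\Big(\sup_{s\le T}|Z_s|>bT\Big)\le C(bT)^2e^{-cb},\qquad\|Z_T\|_4\le CT^2 .
\end{equation}

\begin{lemma}\label{diff}
Assume \eqref{nosweep}. There is $\bar v$ with $|\bar v|\le C$ such that, for $T=2^k-1$ and $k\ge1$,
\[
|\E Z_T-\bar v(T+1)|\le Ck,\qquad\Var Z_T\le CT .
\]
\end{lemma}

\begin{proof}
Let $b$ be a large integer multiple of $k$. Let $V^\pm$ be $Z_T$ plus the displacement during $[T+1,2T+1]$ of the $f_0$-walk from $(Z_T\pm b,T+1)$. Since $f_0$ has range $1$, each $V^\pm$ is a sum of two independent copies of $Z_T$. By \eqref{calm} and monotonicity, $V^--b\le Z_{2T+1}\le V^++b$ outside an event of probability $CT^{-8}$. Together with \eqref{crude}, this gives
\[
V^--\theta\le Z_{2T+1}\le V^++\theta\qquad\text{for some }\theta\ge0\text{ with }\|\theta\|_2\le Ck .
\]
With $z=2\E Z_T$ it follows that $|\E Z_{2T+1}-z|\le Ck$. Moreover,
\[
|Z_{2T+1}-z|\le\max\{(V^+-z)_+,(V^--z)_-\}+\theta .
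\]
The maximum has second moment at most $2\Var Z_T$, because $V^+$ and $V^-$ have the same law. Thus $\sqrt{\Var Z_{2T+1}}\le\sqrt{2\Var Z_T}+Ck$. Iterating the two recursions proves the lemma, with $\bar v=\lim_k2^{-k}\E Z_{2^k-1}$.
\end{proof}

\begin{lemma}\label{steer}
There is an absolute constant $m=m_3>m_2$ such that, under \eqref{nosweep}, one of the following holds at scale $j+m$:
\begin{enumerate}
\item[(a)] level $A-1$ is right-good and level $-(A-1)$ is left-good;
\item[(b)] level $m^2$ is right-good, or level $-m^2$ is left-good.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: parameters.} Let $n$ be a large absolute integer and put
\[
b=4^n,\qquad K=32^n,\qquad R_i=2^{r_i}=8K\,2^{2^n-2^i}\quad(0\le i\le n),\qquad R_{n+1}=R_n,
\]
\[
J=2KR_0,\qquad\tau=4K+J,\qquad N=bJ,\qquad M=8KN .
\]
Then $m=2^n+O(n)$, so any fixed power of $M$ is negligible against $e^{cb}$. Also $m-r_0=12n+4$. The integers $d_i=R_{i+1}/K$ are non-increasing in $i$ and satisfy
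\begin{equation}\label{delay}
d_i\tau\ge R_i^2\qquad(0\le i\le n).
\end{equation}

Split $\psi=\phi_{j,j+r_0}$ into the independent layers $\psi_i=\phi_{j+r_{i+1},j+r_i}$ for $i<n$ and $\psi_n=\phi_{j,j+r_n}$. Layer $i$ has range $R_i^2$ in time. Put $\theta_i=\frac12c_12^{i/2}-C_1$ for $i<n$ and $\theta_n=-r_n^2$. By Lemma \ref{field}(b),(c), and because $a_{j+m}\ge a_j/2$,
\begin{equation}\label{layer}
\P\big(\psi_i\ge\theta_i\text{ on }[-4R_{i+1},4R_{i+1}]\times[0,R_{i+1}^2]\big)\ge1/4 .
\end{equation}
For large $n$ we have $\sum_i\theta_i\ge c2^{n/2}-Cn^2\ge\Theta:=(m-r_0)^2+1$. In this proof, call $(x,t)$ thick if $\psi\ge\Theta$ on $[x-2K,x+4K]\times[t,t+4K]$.

We call the case $|\bar v|\tau\le5b$ \emph{neutral}, and we show that level $A-1$ is then right-good. Together with the mirror image, this gives (a). We call the case $\bar v\tau>5b$ \emph{drifting}, and we show that level $m^2$ is then right-good. The remaining case is the mirror image of the drifting one.

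\emph{Step 2: a comparison chain.} Let $t_k=k\tau$ and $Y_0=0$. Given $Y_k$, let $\Delta_k$ be the displacement of the $f_0$-walk from $(Y_k,t_k)$ during $[t_k,t_k+4K-1]$. Let $e_k$ be the indicator of the event that $\Delta_k\le K$ and
\begin{equation}\label{attempt}
(Y_k,t_k)\to(Y_k+2K,t_k+4K-1)\ \text{ in }\ [Y_k-2K,Y_k+4K]\ \text{ for }f_0+A .
\end{equation}
Put $g_k=e_k\mathbf 1\{(Y_k,t_k)\text{ is thick}\}$ in the neutral case and $g_k=0$ in the drifting case. Define
\[
Y_k'=Y_k+\Delta_k+Kg_k-b,\qquad Y_{k+1}=Y_k'+\Delta_k'-b-\kappa,
\]
where $\Delta'_k$ is the displacement of the $f_0$-walk from $(Y_k',t_k+4K)$ during $[t_k+4K,t_{k+1}-1]$. The integer $\kappa\ge0$ is chosen below.

Successive time windows are separated by gaps of length $1$, and each starting point is determined by $\psi$ and the earlier windows. Hence the sequence $\mathcal S=(\Delta_k,e_k,\Delta_k')_{k\ge0}$ is i.i.d.\ and independent of the layers. We have
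\[
Y_k=S_k+K\sum_{l<k}g_l,\qquad S_k=\sum_{l<k}(\Delta_l+\Delta_l'-2b-\kappa).
\]
By Lemma \ref{diff}, $|\E(\Delta_0+\Delta_0')-\bar v\tau|\le b$ and $\Var(\Delta_0+\Delta'_0)\le CJ$. In the drifting case, choose $\kappa\le C\tau$ so that $\E S_1\in[2b,2b+1]$. In the neutral case take $\kappa=0$, so that $|\E S_1|\le8b$. In the neutral case we also have $\E\Delta_0\le b$ and $\Var\Delta_0\le CK$. Chebyshev's inequality and Lemma \ref{peierls} then give $\P(e_0=1)\ge1/4$.

By \eqref{crude}, clipping $\Delta_k+\Delta_k'$ to $[-b\tau,b\tau]$ changes its mean by at most $1$. With probability at least $1-e^{-cb}$, it changes none of the first $N$ terms. The maximal form of Bernstein's inequality now gives
\begin{equation}\label{bern}
\P\Big(\max_{k\le N}|S_k-k\E S_1|>bN\Big)\le e^{-cb}+2\exp\Big(-\frac{c\,b^2N^2}{NJ+b^2\tau N}\Big)\le Ce^{-cb}.
\end{equation}

\emph{Step 3: the chain meets thick points.} Consider the neutral case and fix $k$. The position $Y_k$ depends on the layers. However, up to an error $R_{i+1}$ it is determined by $\mathcal S$ and a part of the past that layer $i$ has forgotten. Indeed,
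\[
Y^{(i)}=S_k+K\sum_{l<k-d_i}g_l\qquad\text{satisfies}\qquad0\le Y_k-Y^{(i)}\le R_{i+1},
\]
and $Y^{(i)}$ is a function of $\mathcal S$ and of $\psi$ up to time $t_{k-d_i}$. Let $F_i$ be the event in \eqref{layer}, translated to $(Y^{(i)},t_k)$. On $F_0\cap\dots\cap F_n$ the point $(Y_k,t_k)$ is thick.

Let $\mathcal F_i$ be generated by $\mathcal S$, the layers $\psi_0,\dots,\psi_{i-1}$ at all times, and the other layers up to time $t_{k-d_i}$. These $\sigma$-fields increase with $i$. The position $Y^{(i)}$ and the events $F_0,\dots,F_{i-1}$ are $\mathcal F_i$-measurable. By \eqref{delay}, the layer $\psi_i$ after time $t_k$ is independent of $\mathcal F_i$. So $\P(F_i\,|\,\mathcal F_i)\ge1/4$, and conditioning successively for $i=n,\dots,0$ yields
\[
\E\big[g_k\,\big|\,\mathcal S,(g_l)_{l<k-d_0}\big]\ge4^{-n-1}e_k .
\]
Along each residue class modulo $d_0+1$, the $g_k$ therefore dominate independent Bernoulli variables of mean $1/(16b)$. Each class has at least $b^2$ indices below $N$. By Chernoff's bound and a union bound over the classes, with probability at least $1-e^{-cb}$,
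\begin{equation}\label{gain}
K\sum_{k<N}g_k\ge\frac{KN}{32b}\ge10bN .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{bern} and \eqref{gain}, in both cases we have $Y_N\ge N$ and $\max_{k\le N}|Y_k|\le(K+9b)N$ with probability at least $1-Ce^{-cb}$. Let $f_*=f_0+A\mathbf 1\{\psi\ge\Theta\}$ in the neutral case and $f_*=f_0$ in the drifting case.

On the event \eqref{calm} with $D=M^2$, the chain is traced by an $f_*$-subwalk as follows. In the windows it follows the $f_0$-walks used above, except that when $g_k=1$ it follows the subwalk \eqref{attempt} in the first window. That subwalk ends at or above $Y_k+2K\ge Y_k+\Delta_k+K$. In each gap it follows an $f_0$-walk, which loses at most $b$, and then steps down. During $[t_k,t_{k+1}]$ it stays within $3N$ of $Y_k$.

Since $M/4=2KN$, we have shown that $(0,0)\to(N,N\tau)$ in $[-M/4,M/4]$ for $f_*$ with probability at least $1-Ce^{-cb}$. By Lemma \ref{chain}, $\P(G_{j+m}(f_*))\to1$ as $n\to\infty$. With probability tending to $1$ we also have \eqref{flat} and $|\phi_{j+r_0,j+m}|\le\Theta-1$ on $B_{j+m}$. Then $f_0+\phi_{j,j+m}+s\ge f_*$ on $B_{j+m}$, with $s=A-1$ in the neutral case and $s=m^2$ in the drifting case.
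\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{nest} there is $h>0$ with $\alpha(h)>\beta(h)$ and $\alpha(-h)<\beta(-h)$. In the constant field $h$, the walk is homogeneous with positive drift. So we can fix $j_0\ge1$ such that $G_{j_0}(h)$ and its mirror image for $-h$ each have probability at least $1-\eps_0/2$. By \eqref{dudley} we can fix $A\ge2m_3^2+2$, independent of $\delta$, such that $\sup_{B_{j_0}}|\phi_{\le j_0}|\le A/2-h$, in the original units, with probability at least $1-\eps_0/2$. Put
\[
\delta_0=\min\{1/m_0,\ 1/j_0,\ 1/(Am_3)\}.
\]
For $\delta\le\delta_0$ we have $a_{j_0}\ge1/2$, so \eqref{hyp} holds at $j_0$ with $u_{j_0}=0$. Also \eqref{standing} holds for all $m\le m_3$.

Assume \eqref{hyp} at scale $j$. We claim that, for some $m\in\{m_1,m_2,m_3\}$, alternative (a) or (b) of Lemma \ref{steer} holds at scale $j+m$. If $f_0$ sweeps both ways at width $M_1$, then Lemma \ref{sweep}(i) and its mirror image give (a). Otherwise we may assume that $f_0$ does not sweep left at width $M_1$, and hence not at width $M_2$. If it sweeps right at width $M_2$, then Lemma \ref{sweep}(ii) gives (b). If not, Lemma \ref{steer} applies.

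In case (b), Lemma \ref{peierls} or its mirror image supplies a good level of modulus $A+m^2$ on the other side, and $A+2m^2\le2A-2$. So in all cases there are a right-good level $s^+$ and a left-good level $s^-$ at scale $j+m$ with $s^+-s^-\le2(A-1)$. Let $u_{j+m}$ be the bias midway between them. Since
\[
Aa_{j+m}\ge A(1-\delta m)a_j\ge(A-1)a_j,
\]
the hypothesis \eqref{hyp} holds at scale $j+m$. Moreover $|u_{j+m}-u_j|\le Aa_j$.

Let $\J$ be the set of scales obtained by iterating this step. The $u_j$ converge along $\J$ to some $u_c$, and $|u_j-u_c|\le Aa_j/(1-2^{-\delta})$. Take $\Lambda_0=A+A/(1-2^{-\delta})$.
\end{proof}

\section{Limit theorems}\label{limits}

From now on $\delta\le\delta_0$ is fixed. Constants may depend on $\alpha,\beta,\delta$ and on the parameter $\Lambda$ below, but never on $j\in\J$. We continue to use $j$-units, and we write $X^s$ for the $(\phi+u_c+s)$-walk from $(0,0)$.

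\subsection{Barriers and long times}

\begin{lemma}\label{barrier}
Let $\Lambda\ge0$, $j\in\J$, $j+m_0\le k\le\infty$ and $r\ge1$. With probability at least $1-Ce^{-cr^\delta}$ there is a $(\phi_{\le k}+u_c-\Lambda)$-subwalk on $[0,1]$ with values in $[-r,0]$.
\end{lemma}

We call such a subwalk a \emph{barrier} of width $r$ at $(0,0)$.

\begin{proof}
We may assume that $r$ is large. Let $i=\min(k,\,j+m_0+\lfloor\frac12\log_2r\rfloor)$. Let $E_x$ be the event that $G_j(\phi_{\le j}+u_c+\Lambda_0;x,0)$ occurs and $\phi_{j,i}\ge\Lambda_0+\Lambda+1$ on $B_j(x,0)$. By Theorem \ref{main} and Lemma \ref{field}(d), $\P(E_x)\ge c$. These events are independent at spacing $C\sqrt r$. So some $E_x$ with $x\in[1-r,-2]$ occurs, with probability at least $1-Ce^{-c\sqrt r}$. By Lemma \ref{field}(a), $|\phi_{i,k}|\le1$ on $[-r,0]\times[0,1]$ with probability at least $1-Cre^{-cr^\delta}$; this is trivial if $i=k$. On both events, the subwalk given by $E_x$ is a barrier.
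\end{proof}

For integers $T\ge1$, let $b_T=\lceil T^{1/10}\rceil$ and let $\mu(T,s)$ be the expectation of $X^s_T/T$ clipped to $[-b_T,b_T]$.

\begin{lemma}\label{sprinkle}
For every $\Lambda\ge0$ there is $T_0$ such that, for all $j\in\J$, $T\ge T_0$, $s\ge-\Lambda$ and real $t\ge T^2$,
\[
\P\big(X_t^{s+\eta}<(\mu(T,s)-\eta)\,t\big)\le t^{-2},\qquad\text{where }\eta=T^{-\delta/8}.
\]
\end{lemma}

\begin{proof}
Put $\eps=T^{-\delta/6}$ and $b=b_T$. We first show that, for large $T$,
\begin{equation}\label{onestep}
\P\big(X_t^{s+2\eps}<(\mu(T,s)-2\eps)\,t\big)\le T^{-8}\qquad(T^2\le t\le T^4).
\end{equation}
Let $k$ be maximal with $4^{k-j}\le\sqrt T$, and let $f=\phi_{\le k}+u_c+s+\eps$. Let $\mathcal G$ be the event that $|\phi_{k,\infty}|\le\eps$ on the rectangle $[-T^5,T^5]\times[0,T^5]$ and that there is a barrier of width $b$ at each of its integer points. We have $a_k/a_j\le CT^{-\delta/4}$. So by Lemmas \ref{field}(a) and \ref{barrier}, $\P(\mathcal G^c)$ decays faster than any power of $T$.

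On $\mathcal G$ we have $\phi+u_c+s\le f\le\phi+u_c+s+2\eps$ in the rectangle. Let $U$ be either $X^{s+2\eps}$ or an $f$-walk started in $[-T^5/2,T^5/2]$. On $\mathcal G$, up to time $T^4$, the following two facts hold.
\begin{enumerate}
\item[(1)] If $U\ge x$ at some time, where $-T^5/2\le x\le T^5$, then $U\ge x-b(t'+3)$ a time $t'$ later. This follows by using one barrier in each unit of time.
\item[(2)] Let $U'$ be a walk started at or below $U$, in a field that is at most that of $U$ in the rectangle. Then $U\ge\min(U',T^5/2)$. Indeed, the order persists until $U$ leaves the rectangle. By (1), it can leave only on the right, and it then stays above $T^5/2$.
\end{enumerate}

Let $\tau=T+\lceil\sqrt T\rceil$, $Y_0=0$ and $Y_{l+1}=Y_l+\bar Z_l-2b(\tau-T)$. Here $\bar Z_l$ is the displacement of the $f$-walk from $(Y_l,l\tau)$ during a time $T$, clipped to $[-bT,bT]$. The $\bar Z_l$ are i.i.d., because $f$ has range at most $\sqrt T$ in time. By (2), $\E\bar Z_0\ge T(\mu(T,s)-2b\P(\mathcal G^c))$. By (1), (2) and induction, on $\mathcal G$ we have $X^{s+2\eps}_{l\tau}\ge Y_l$ for $l\tau\le T^4$. Therefore
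\[
X_t^{s+2\eps}\ge Y_{\lfloor t/\tau\rfloor}-b(\tau+3).
\]
By Hoeffding's inequality, the average of the first $\lfloor t/\tau\rfloor$ variables $\bar Z_l/T$ is within $\eps$ of its mean, except with probability $2e^{-cT\eps^2/b^2}$. All other errors in the speed are $O(b/\sqrt T)=o(\eps)$. This proves \eqref{onestep}.

Taking $t=T^2$ in \eqref{onestep} gives $\mu(T^2,s+2\eps)\ge\mu(T,s)-3\eps$. Iterate this along $T,T^2,T^4,\dots$, and then apply \eqref{onestep} at the stage whose time range contains $t$. The total changes of bias and of speed are each at most $3\sum_{i\ge0}T^{-2^i\delta/6}\le\eta$.
\end{proof}

\subsection{Proofs of Theorems \ref{T1}--\ref{T3}}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $j=\min\J$ and put $\bar\mu(s)=\limsup_T\mu(T,s)$, which is finite and non-decreasing in $s$. Lemma \ref{sprinkle} and the Borel--Cantelli lemma give $\liminf_tX_t^{s'}/t\ge\bar\mu(s)$ a.s.\ whenever $s'>s$. Non-integer times cause no difficulty, since the rates are bounded. The mirror image gives $\limsup_tX_t^{s'}/t\le\bar\mu(s)$ whenever $s'<s$. This is \eqref{LLN}, where $v$ is $\bar\mu$ expressed in the original units.

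Now let $j\in\J$ be arbitrary and let $T=2K-1$. By Lemmas \ref{peierls} and \ref{field}(a), $X_T^{\Lambda_0+T}\ge T/2$ with probability at least $1-Ce^{-cT}$. So $\mu(T,\Lambda_0+T)\ge1/3$ for large $T$. Fix such a $T\ge T_0$ with $T^{-\delta/8}\le1/12$, where $T_0$ corresponds to $\Lambda=0$. With $\Lambda_1=\Lambda_0+T+1$, Lemma \ref{sprinkle} gives
\begin{equation}\label{ballistic}
\P\big(X_t^{\Lambda_1}<t/4\big)\le t^{-2}\qquad(t\ge C).
\end{equation}
In the other direction, the mirror image of Lemma \ref{sprinkle}, with $\Lambda=s=2$ and $T=T_0$, gives $\limsup_tX^1_t/t\le b_{T_0}+1$ a.s.

The unit of speed is $2^{-j}=a_j^{1/\delta}$. In the original units we have thus shown that, for all $j\in\J$,
\[
v(u)\ge\tfrac14a_j^{1/\delta}\ \text{ if }u>u_c+\Lambda_1a_j,\qquad v(u)\le Ca_j^{1/\delta}\ \text{ if }u<u_c+a_j .
\]
Since $\J$ has bounded gaps and $v$ is monotone and bounded, \eqref{speed} follows for the sign $+$. The sign $-$ is its mirror image.
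\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For \eqref{upper}, take the least $j\in\J$ with $4^j\ge t$, so that $4^j\le Ct$. Apply Lemma \ref{barrier} and its mirror image with $k=\infty$, $\Lambda=0$ and width $cr$.

For \eqref{lower} we may assume that $r$ is large and that the sign is $+$. Take the largest $j\in\J$ with $T:=4^{-j}t\ge16r^2$, so that $T\le Cr^2$. In $j$-units it suffices to bound $\P(X^0_T\ge T/4)$ from below. By \eqref{ballistic}, and by using barriers of width $\lceil T^{1/5}\rceil$ on both sides, the following has probability at least $3/4$: the walk $X^{\Lambda_1}$ stays in $I=[-T^{5/4},T^{5/4}]$ up to time $T$ and ends at or above $T/4$.

Let $i$ be minimal with $2^{i-j}\ge T^{5/4}$. By Lemma \ref{field}(a), $|\phi_{i,\infty}|\le1$ on $B_i$ with probability at least $3/4$. Hence, with probability at least $1/2$,
\[
(0,0)\to(T/4,T)\ \text{ in }I\ \text{ for }\phi_{\le i}+u_c+\Lambda_1+1 .
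\]
This event is independent of the event that $\phi_{i,\infty}\ge\Lambda_1+1$ on $B_i$. By Lemma \ref{field}(d), the latter has probability at least
\[
c\exp(-Ca_j^2/a_i^2)\ge c\exp(-CT^{5\delta/2})\ge c\exp(-Cr^{5\delta}).
\]
On both events $X_T^0\ge T/4$, which proves \eqref{lower}. The variance bounds follow from \eqref{upper}, and from \eqref{lower} with $r=1$ and both signs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix a time horizon $t_0$ and a small $h>0$. For $n\ge1/h$, take the least $j\in\J$ with $4^j\ge hn$, so that $4^j\le Chn$. By Lemma \ref{barrier}, there are barriers of width $\lceil h^{-1/4}\rceil$ on both sides of every integer point of $[-h^{-2},h^{-2}]\times[0,h^{-2}]$, with a probability that tends to $1$ as $h\to0$, uniformly in $n$. On this event, for small $h$ and in the original units,
\[
|X_{nt}-X_{ns}|\le Ch^{1/4}\sqrt n\qquad\text{whenever }s,t\le t_0\text{ and }|t-s|\le h .
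\]
This gives tightness and continuity of the limit points. By \eqref{lower}, any limit point $W$ satisfies $\P(W_1\ge r)\ge ce^{-Cr^{5\delta}}$ for all $r\ge1$. Since $5\delta<2$, the variable $W_1$ is not Gaussian.
\end{proof}

\subsection{Einstein relation: proof of Theorem \ref{T4}}

For the rates \eqref{heatbath}, the law of $-X$ under $\P_u$ is that of $X$ under $\P_{-u}$. By Theorem \ref{T1}, $u_c$ is the only bias at which $X_t/t\to0$, so $u_c=0$. Then \eqref{speed} gives $|v(u)/u|\le C|u|^{1/\delta-1}\to0$, while $\Var_0(X_t)\ge ct$ for large $t$ by Theorem \ref{T2}. \qed

\end{document}
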